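# $\mathrm{SL}_n(\mathbb Z)$ is not profinitely rigid for large $n$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For all sufficiently large $n$ we construct infinitely many pairwise non-isomorphic, finitely presented subgroups of infinite index in $\mathrm{SL}_n(\mathbb Z)$ whose inclusions induce isomorphisms of profinite completions.

## 1. Introduction

A finitely generated residually finite group is *profinitely rigid* if its profinite completion determines it among such groups. It is *Grothendieck rigid* if no inclusion of a proper finitely generated subgroup induces an isomorphism of profinite completions. We address two questions.

1. Is $\mathrm{SL}_n(\mathbb Z)$ profinitely rigid for $n\ge3$? See [KK2, Problem 2.9] and [B2, Question 11.4].
2. Are arithmetic groups with the congruence subgroup property Grothendieck rigid? This was asked by Platonov and Tavgen' [PT].

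**Previous results.** Aka [A] showed that a profinite isomorphism class contains only finitely many commensurability types of higher rank lattices. Kammeyer–Kionke [KK1] and Weiss Behar [WB] constructed many non-isomorphic lattices with isomorphic completions. These results compare arithmetic groups with each other.

Spitler's work [Sp] reduces Question 1 to Question 2. Kammeyer–Spitler [KS] and Baumann–Kammeyer [BK] obtained classification theorems conditional on Grothendieck rigidity. According to [BK], Question 2 had apparently not been decided for any arithmetic group with the congruence subgroup property.

Grothendieck rigidity is known to fail for certain direct products. Platonov–Tavgen' [PT] gave the first examples and Bridson–Grunewald [BG] the first finitely presented ones. Bass–Lubotzky [BL] found examples in products of rank one lattices.

**New results.**

**Theorem A.** *There is $n_0$ such that, for every $n\ge n_0$, the group $\mathrm{SL}_n(\mathbb Z)$ contains infinitely many pairwise non-isomorphic, finitely presented, torsion-free subgroups $\Lambda$ of infinite index for which $\widehat\Lambda\to\widehat{\mathrm{SL}_n(\mathbb Z)}$ is an isomorphism.*

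**Theorem B.** *Let $\mathcal O$ be a ring of $S$-integers in a number field with a real embedding, and let $n\ge n_0$. Then $\mathrm{SL}_n(\mathcal O)$ contains a finitely presented subgroup of infinite index whose inclusion induces an isomorphism of profinite completions.*

Thus both questions have negative answers, even among finitely presented groups.

Grothendieck [G, Theorem 1.2] proved that such an inclusion induces an equivalence of representation categories over every commutative ring. So every finite-dimensional representation of a group $\Lambda$ in Theorem A extends uniquely to $\mathrm{SL}_n(\mathbb Z)$. These groups are therefore thin and superrigid. Unlike the examples in [BL], they have simple Zariski closure.

The constant $n_0$ is very large and we do not estimate it. Small $n$, in particular $n=3$, remain open.

**Outline.** We present $\mathrm{GL}_n(\mathbb Z)$ by triangles of matrices joining finitely many reflection subgroups, each of which is a direct product (§3). From this we build a complex of groups with the same finite quotients as $\mathrm{GL}_n(\mathbb Z)$ (§5). We then replace its vertex groups by fibre products of the kind used in [PT] and [BG]. Finite quotients cannot detect this change. The fibre products can nevertheless be chosen so sparse (§6) that a ping-pong argument (§4) embeds the new fundamental group in $\mathrm{GL}_n(\mathbb Z)$.

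## 2. Auxiliary groups

A subgroup is *dense* if it surjects onto every finite quotient. Two homomorphisms to a finite group that agree on a dense subgroup are equal. "No finite quotients" means no nontrivial ones. We use the following results.

**(F1)** [H, DV] Higman's group $B$ has a finite aspherical presentation and no finite quotients. It contains a free group $F$ of rank two.

**(F2)** [Sa, Theorem 1.1] A finitely generated group with a recursive aspherical presentation embeds in a group with a finite aspherical presentation.

**(F3)** [HW] For every finitely presented $G$ there is an epimorphism $Y\to G$ with finitely generated kernel, where $Y$ is finitely presented and virtually embeds in a right-angled Artin group. If $G$ has no finite quotients, we may pass to finite index and assume that $Y$ itself embeds. The kernel is then dense in $Y$.

**(F4)** Let $Q$ be of type $F_3$, with no finite quotients and $H_2(Q,\mathbb Z)=0$. Let $A,A'$ be finitely presented groups mapping onto $Q$, one with finitely generated kernel. Then the fibre product $P\le A\times A'$ is finitely presented [BHMS, Theorem B], and $\widehat P\to\widehat A\times\widehat{A'}$ is an isomorphism [B1, Theorem 2.2].

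**(F5)** [M, Corollary 10.3] For $n\ge3$, the Steinberg relations and $(e_{12}e_{21}^{-1}e_{12})^4=1$ present $\mathrm{SL}_n(\mathbb Z)$. Hence $\mathrm{GL}_n(\mathbb Z)$ has a finite presentation on the elementary matrices and one sign change in which each relation involves at most four coordinates.

A *star group* is built from a finitely generated free group $E$ and finitely many copies $B_\alpha$ of $B$. For each $\alpha$, one amalgamates a finitely generated subgroup $K_\alpha$ of the copy of $F$ in $B_\alpha$ with an isomorphic subgroup of $E$.

**Lemma 2.1.** *There is a group $Q$ as in (F4) with the following property. For every star group $U$ and finite $\Psi\subset Q$, some retraction $U*Q\to Q$ kills no nontrivial element whose $Q$-syllables all lie in $\Psi$.*

*Proof.* Star groups have finite aspherical presentations, which can be enumerated recursively. So their free product $G_*$ has a recursive aspherical presentation on generators $g_1,g_2,\dots$. Form the HNN extension of $G_**F(a,b)$ with relations
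$$ta^rba^{-r}t^{-1}=g_rb^rab^{-r}\qquad(r\ge1).$$
Eliminating the $g_r$ gives a recursive aspherical presentation on $a,b,t$. By (F2), all star groups embed in one group $G_0$ with a finite classifying space.

Following [BDH], let $H^\sharp$ be the double HNN extension of $H\times H$ that conjugates $H=H\times1$ to $1\times H$ and to the diagonal. Then $H\le[H^\sharp,H^\sharp]$. Consider a central extension of $H^\sharp$. Let $\beta$ be its class restricted to $H$, and let $\omega$ be the commutator pairing between the two factors. Restricting to the diagonal gives $\beta=2\beta\pm[\omega]$. As $\omega$ is bimultiplicative, $\beta$ vanishes on $[H,H]$. Hence every central extension of $G_1=G_0^{\sharp\sharp}$ splits over $G_0$.

The group $G_1$ has a finite classifying space. Attach a copy of $B$ along the infinite cyclic group generated by each of finitely many nontrivial generators of $G_1$. The resulting group has a finite classifying space and is generated by copies of $B$. Its universal central extension $Q_1$ is therefore of type $F_3$, has no finite quotients, has $H_2=0$, and contains $G_0$.

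Put $Q=Q_1*Q_1$. A nontrivial element fixes at most two ends of the Bass–Serre tree. So there is a half-tree $\mathcal H$, with root $v$, that each element of $\Psi\setminus\{1\}$ moves off itself. Embed $U$ in the stabilizer of $v$. Its nontrivial elements map the complement of $\mathcal H$ into $\mathcal H\setminus\{v\}$. Ping-pong finishes the proof. ∎

Apply (F3) to $B$ and to $Q$. Embed both resulting groups $Y$ in one right-angled Artin group $\mathbb A_0$, and then conjugate them by $g_0$ inside $\mathbb A=\mathbb A_0*\langle g_0\rangle$. Fix finite generating sets of the two kernels, written as words $g_0ug_0^{-1}$ with $u$ a word in $\mathbb A_0$. Let $\ell$ be the total length of these words.

Let $W_0$ be the right-angled Coxeter group obtained from $\mathbb A$ by replacing each vertex group $\langle g\rangle$ with an infinite dihedral group $\langle s_g,s_g'\rangle$. For $D\ge2$, the map $g\mapsto(s_gs_g')^D$ is an embedding $\iota_D:\mathbb A\to W_0$. Its image dies in the graph product of dihedral groups of order $2D$. The normal form in that graph product gives:

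**(2.1)** *Nontrivial elements of the normal closure of $\iota_D(\mathbb A)$ have length at least $2D$.*

Under $\iota_D$, each chosen kernel generator becomes a word $s_1\cdots s_m$. Write $w_r=s_1\cdots s_r$ for $0\le r\le m$.

**(2.2)** *For $0<r<m$ we have $w_r\notin\iota_D(Y)$. Each right coset of $\iota_D(Y)$ contains at most $2\ell$ of the $w_r$, counted with multiplicity over all the chosen generators.*

For the first claim, retract onto $\langle s_{g_0},s'_{g_0}\rangle$. For the second, the prefixes ending along one block $(s_gs_g')^{\pm D}$ have distinct images in the above quotient, except for the two endpoints.

The group $W_0$ and the number $\ell$ do not depend on $D$. We choose $D$ in §5.

## 3. A presentation of $\Gamma=\mathrm{GL}_n(\mathbb Z)$

### Vertices, colours and frames

Let $I=\{1,\dots,2\ell+17\}$ be the set of *vertices*. The *colours at $i$* are the unordered pairs $ij$ with $j\ne i$, and two private colours $i+$ and $i-$.

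For each colour $c$, take a copy $W_c$ of $W_0$, with Coxeter generating set $S_c$. These generators are called *letters*. Those of a colour $i-$ are *partner letters*. Let $S$ be the set of all letters and $S_i$ the set of letters with a colour at $i$. Thus $S_i\cap S_j=S_{ij}$. Put
$$L_i=W_{i+}*\mathop{\ast}_{j\ne i}W_{ij},\qquad W_i=L_i\times W_{i-}.$$

For letters $s,t$, put $a_{ss}=2$. Put $a_{st}=0$ if $s\ne t$ belong to some $S_i$ and commute in $W_i$. Put $a_{st}=-3$ otherwise.

For each $i$, add a private copy $S_i'=\{s':s\in S_i\}$ of $S_i$. Set $a_{ss'}=a_{s's}=1$, and let all other new entries be zero. Write $T_i=S_i\sqcup S_i'$ and $T=\bigcup T_i$. The matrix $(a_{st})_{s,t\in T_i}$ is unimodular.

Set $n_0=|T|^2+|T|+1$ and fix $n\ge n_0$. Label distinct basis vectors of $\mathbb Z^n$ as $\mathbf e_0,\mathbf e_s,\mathbf e_{st}$ for $s,t\in T$. Define
$$v_t=\sum_{s\in T}\mathbf e_{st},\qquad f_s=\mathbf e_s^*+\sum_{t\in T}a_{st}\mathbf e_{st}^*,\qquad\text{so that } f_s(v_t)=a_{st}.$$

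A *frame* on $J\subset T$ is a family $(v_t',f_t')_{t\in J}$ whose vectors extend to a basis of $\mathbb Z^n$ and whose covectors extend to a basis of the dual. Its *matrix* is $(f_s'(v_t'))$. The group $\Gamma$ acts by $x(v,f)=(xv,fx^{-1})$.

The family $(v_t,f_t)$ is a frame, as one sees by pairing with the $\mathbf e_{tt}^*$ and $\mathbf e_t$. We call it, and the entries $a_{st}$, *standard*. Let $\Gamma_i$ be the stabilizer of the standard frame on $T_i$.

**Lemma 3.1.** *The group $\Gamma$ is transitive on the frames on $J$ with a given matrix. Every extension of the matrix of a frame to a larger subset of $T$ is realized by an extension of the frame.*

*Proof.* Let $r=|J|$ and make the vectors the first $r$ basis vectors. The covectors form a surjective matrix $(M\mid M')$, where $M$ is the matrix of the frame. We may perform column operations on $M'$ and add columns of $M$ to columns of $M'$.

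Since $n\ge3r$, we can make $r$ columns of $M'$ zero. By surjectivity we can turn these into the identity matrix, and then clear the rest. So the frame is equivalent to $(M\mid1\mid0)$. This form also realizes every $M$, and the second claim follows from transitivity. ∎

**Lemma 3.2.** *Each $\Gamma_i$ has a finite generating set in which every element lies in some $\Gamma_j$ with $j\ne i$. Homomorphisms $\theta_i:\Gamma_i\to G$ that agree on pairwise intersections extend to $\Gamma$.*

*Proof.* By unimodularity, $\Gamma_i=\mathrm{GL}(K)$, where $K=\bigcap_{s\in T_i}\ker f_s$ contains $\mathbf e_0$. So $\Gamma_i$ is generated by the sign change of $\mathbf e_0$ and the transvections $1+v\otimes\mathbf e_0^*$ and $1+\mathbf e_0\otimes f$. Here $v\in K\cap\ker\mathbf e_0^*$, and $f$ kills $\mathbf e_0$ and all $v_t$ with $t\in T_i$.

These $v$ are spanned by basis vectors and vectors $\mathbf e_{st}-a_{st}\mathbf e_s$. These $f$ are spanned by dual basis vectors and covectors $\mathbf e_{st}^*-\mathbf e_{tt}^*$. Hence $\Gamma_i$ has finitely many generators, each involving $\mathbf e_0$ and at most two other coordinates.

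A given coordinate occurs in the standard frame on $T_j$ for at most four $j$. Since $|I|\ge17$, the first claim follows. Moreover, the general linear group on any four coordinates lies in some $\Gamma_j$. By (F5), the $\theta_j$ therefore define a homomorphism on $\Gamma$. It agrees with $\theta_i$ on the generators just described. ∎

### Arrows

An *arrow* is a triple $(i,x,j)$, with $i\ne j$ and $x\in\Gamma$, such that:

- $x$ fixes $(v_s,f_s)$ for every $s\in S_{ij}$;
- the pairs $(v_s,f_s)_{s\in T_i}$ and $x(v_t,f_t)_{t\in T_j}$ together form a frame on $T_i\cup T_j$.

Let $(m_{st})$ be the matrix of this frame. The *sides* of the arrow are $S_i\setminus S_j$ and $S_j\setminus S_i$. Letters $s,t$ on opposite sides form a *zero pair* if $m_{st}=0$ or $m_{ts}=0$. The arrow is *admissible* if the following hold.

**(A1)** $m_{st}\le0$ whenever $s,t$ are on opposite sides.

**(A2)** On at least one side, each letter lies in at most one zero pair, and partner letters lie in none.

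**(A3)** Some vertex $l\ne i,j$ is *clean*: $m_{st}=a_{st}$ for all $s,t\in S_{il}\cup S_{jl}$.

Admissibility passes to the inverse $(j,x^{-1},i)$. Arrows with standard matrix are admissible. By Lemma 3.1, they are exactly the triples with $x\in\Gamma_i\Gamma_j$.

Let $\mathcal X$ be an inverse-closed set of admissible arrows containing all $(i,1,j)$. Let $G(\mathcal X)$ be generated by symbols $[i,x,j]$ for the arrows in $\mathcal X$, subject to all relations among them of the forms
$$[i,1,j]=1,\qquad[j,x^{-1},i]=[i,x,j]^{-1},\qquad[i,x,j][j,y,l]=[i,xy,l].$$

**Proposition 3.3.** *Every finite set of admissible arrows lies in a finite $\mathcal X$ for which $[i,x,j]\mapsto x$ is an isomorphism $G(\mathcal X)\to\Gamma$.*

*Proof. Step 1: reduction to standard matrices.* Let $l$ be clean for an admissible arrow $(i,x,j)$. Extend its matrix to $T_i\cup T_j\cup T_l$ by standard entries, and extend its frame accordingly. The part on $T_l$ has standard matrix, so it is a translate of the standard frame by some $y\in\Gamma$.

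This factors the arrow as $(i,y,l)(l,y^{-1}x,j)$. The zero pairs of the factors are zero pairs of the original arrow, on the same sides. So both factors satisfy (A1) and (A2).

Every nonstandard entry of $(i,y,l)$ has an index in $S_{jl}$. Hence any $l'\notin\{i,j,l\}$ is clean for it. Factoring through $l'$ gives a standard arrow from $i$ to $l'$, and an arrow from $l'$ to $l$ whose nonstandard entries join $S_{il'}$ to $S_{jl}$. Any fifth vertex is clean for the latter, and factoring through it gives two standard arrows. The factor $(l,y^{-1}x,j)$ is treated symmetrically.

*Step 2: the set $\mathcal X_\infty$ of all admissible arrows.* For $g\in\Gamma_i$, the element $\theta_i(g)=[i,g,j]$ of $G(\mathcal X_\infty)$ is independent of $j$. For $h\in\Gamma_i\cap\Gamma_j$, the relation $[i,g,j][j,h,l]=[i,gh,l]$ reads
$$\theta_i(g)\theta_j(h)=\theta_i(gh).$$
Taking $g=1$ shows that the $\theta_i$ agree on intersections. By Lemma 3.2 they are homomorphisms, and they extend to $\theta:\Gamma\to G(\mathcal X_\infty)$.

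For $g\in\Gamma_i$ and $h\in\Gamma_j$ we get $[i,gh,j]=[i,g,l][l,h,j]=\theta(gh)$. By Step 1, $[i,x,j]=\theta(x)$ for every admissible arrow. So $G(\mathcal X_\infty)\cong\Gamma$.

*Step 3: finiteness.* Steps 1 and 2 derive every admissible arrow, by inversions and compositions, from one finite set $\mathcal X_1$. This set consists of the identity arrows and arrows carrying the generators in Lemma 3.2.

The finite sets $\mathcal X\supset\mathcal X_1$ that contain a derivation of each of their members form a directed system exhausting $\mathcal X_\infty$. Their groups are quotients of the finitely generated group $G(\mathcal X_1)$, with direct limit $\Gamma$. Since $\Gamma$ is finitely presented, they eventually equal $\Gamma$. ∎

## 4. Ping-pong

Let a letter $s$ act on $\mathbb R^n$ by the reflection $\xi\mapsto\xi-f_s(\xi)v_s$. This is a Tits–Vinberg representation of each $W_j$.

**Lemma 4.1.** *Suppose $f_s(\xi)\ge0$ for all $s\in S_j$. Let $g=s_m\cdots s_1$ be reduced in $W_j$, and put $b_p=f_{s_p}(s_{p-1}\cdots s_1\xi)$. Then*
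$$g\xi=\xi-\sum_p b_pv_{s_p},\qquad b_p\ge f_{s_p}(\xi).$$
*Moreover, $b_p\ge2b_r$ whenever $r<p$ and the letters $s_r,s_p$ are equal or do not commute.*

*Proof.* The formula is immediate. We prove the inequalities by induction on $p$. If $s_p$ has not occurred earlier, then $b_p=f_{s_p}(\xi)+3\sum b_r$, summed over earlier letters not commuting with $s_p$.

Otherwise let $p'$ be its previous occurrence. Then $b_p=-b_{p'}+3\Sigma$, where $\Sigma$ is the same sum restricted to $p'<r<p$. This sum is nonempty because the word is reduced. So $\Sigma\ge2b_{p'}$ and $b_p\ge2\Sigma$. Indices $r<p'$ are handled through $b_{p'}$. ∎

Put $\psi_j=\sum_{s\in S_j}f_s$. Then $\psi_j(v_t)\le-1$ for $t\in S_j$, so
$$\psi_j(g\xi)\ge\psi_j(\xi)+\sum_p b_p.\tag{4.1}$$
In particular the representation is faithful. We regard $W_j$ as a subgroup of $\Gamma$.

**Proposition 4.2.** *Let $\mathcal X$ be a finite set of admissible arrows and let $\lambda>1$. There is $R\ge2$ with the following property. Let $(i_{p-1},x_p,i_p)\in\mathcal X$ and $\kappa_p\in W_{i_p}$, with $p$ taken modulo $k$. Suppose that every element of every double coset*
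$$W_{i_{p-1}i_p}\,\kappa_p\,W_{i_pi_{p+1}}$$
*has length at least $R$. Then $x_1\kappa_1\cdots x_k\kappa_k$ has spectral radius at least $\lambda$.*

*Proof.* Choose $C$ with $\|x\|(1+2\sum_{t\in S}\|v_t\|)\le C$ for all $x$ occurring in $\mathcal X$. For $Z\subset S_j$, put
$$\mathcal C_j(Z)=\{\xi\ne0:\ f_s(\xi)\ge0\text{ for }s\in Z,\quad f_s(\xi)\ge\varepsilon\|\xi\|\text{ for }s\in S_j\setminus Z\}.$$
Fix $\varepsilon\le1/(10C|S|)$ positive and small enough that these sets are nonempty.

*Claim. The following holds for large $R$. Let $(i,x,j)\in\mathcal X$ and $\xi\in\mathcal C_j(Z)$. Let $g\in W_j$ be shortest in $W_{ij}g$, and suppose all elements of $gW_Z$ have length at least $R-1$. Then $xg\xi\in W_{Z'}\xi'$, where $Z'$ is $S_{ij}$ or a singleton, $\xi'\in\mathcal C_i(Z')$, and $\|\xi'\|\ge\lambda\|\xi\|$.*

Write $g=g'g''$, with $g'$ shortest in $gW_Z$, and apply Lemma 4.1 to the concatenated reduced word. Each letter of $g'$ that lies in $Z$ fails to commute with some letter to its right in $g'$. By induction, $b_p\ge\varepsilon\|\xi\|$ at every position of $g'$. Some letter occurs at least $(R-1)/|S|$ times in $g'$, so
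$$b:=\max_p b_p\ge2^{(R-1)/|S|-1}\varepsilon\|\xi\|.$$
Thus $\|\xi\|=o(b)$, uniformly as $R\to\infty$.

Write $g\xi=\xi-\sum_u\mu_uv_u$. The values $b_p$ at least double along the occurrences of a letter, so $0\le\mu_u\le2b$. Hence $\eta=xg\xi$ has norm at most $Cb$.

Let $t$ be the letter at which $b$ is attained. It commutes with all letters to its left, so $t\notin S_{ij}$. Also $b\le f_t(\xi)+3\sum_{u\ne t}\mu_u$. Hence some $t'\ne t$ has $\mu_{t'}\ge b/(4|S|)$. We now estimate $f_s(\eta)$ for $s\in S_i$.

- If $s\in S_{ij}$, then $f_s(\eta)=f_s(g\xi)$ and $sg$ is reduced. By Lemma 4.1 this value is nonnegative. It is at least $2b$ if $t$ is not a partner letter.
- If $s\in S_i\setminus S_j$, then $f_s(\eta)=o(b)+\sum_u\mu_u|m_{su}|$ by (A1). This is at least $b/(4|S|)-o(b)$ unless $m_{st}=m_{st'}=0$. In that case call $s$ *exceptional*.

If no letter is exceptional, take $Z'=S_{ij}$ and $\xi'=\eta$.

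Suppose $s$ is exceptional. If $t'\notin S_{ij}$, then $s$ lies in two zero pairs. If $t'\in S_{ij}$, then $s$ is a partner letter lying in a zero pair. So (A2) must hold on the side containing $t$. Hence $s$ is unique and $t$ is not a partner letter. Take $Z'=\{s\}$. Let $\xi'=\eta$ if $f_s(\eta)\ge0$, and $\xi'=s\eta=\eta+o(b)$ otherwise.

In both cases, for large $R$, we have $\|\xi'\|\le2Cb$ and $f_s(\xi')\ge b/(5|S|)$ for all $s\in S_i\setminus Z'$. This proves the claim.

Now apply powers of $\gamma=x_1\kappa_1\cdots x_k\kappa_k$, from right to left, to a vector $\xi_0\in\mathcal C_{i_0}(S_{i_0i_1})$. Before a factor $x\kappa$ is applied, the vector has the form $w\xi$. Here $\xi\in\mathcal C_j(Z)$ and $w\in W_{jl}W_Z$, where $jl$ is the colour to the right of $\kappa$, and $Z$ is $S_{jl}$ or a singleton.

Write $\kappa w=ug$, with $u\in W_{ij}$ and $g$ shortest in $W_{ij}g$. The claim applies to $g$, and $x$ commutes with $u$. So the new vector again has this form. By (4.1), $\psi_{i_0}(\gamma^N\xi_0)\ge\varepsilon\lambda^N\|\xi_0\|$ for all $N$. ∎

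## 5. A complex of groups with the finite quotients of $\Gamma$

### Order of choices

Given a vertex $j$ and a partial map $\nu:S_j\to S\setminus S_j$, modify the standard frame on $T_j$ by
$$v_t^\nu=v_t-\mathbf e_{\nu(t)t},\qquad f_t^\nu=f_t-a_{t\nu(t)}\mathbf e^*_{t\nu(t)}$$
wherever $\nu$ is defined. The pairings between $t$ and $\nu(t)$ become zero, so the reflection $\nu(t)$ fixes $(v_t^\nu,f_t^\nu)$. The modified frame on $T_j$ still has standard matrix. Choose $x(j,\nu)\in\Gamma$ carrying the standard frame to it.

Choose $\mathcal X$ by Proposition 3.3 so that it contains every admissible arrow whose middle term has the form
$$x(j,\nu)\qquad\text{or}\qquad x(j,\nu)^{-1}s\,x(j',\nu')\quad(s\in S).$$
There are finitely many such arrows.

Fix $\lambda>1$ and an integer $q\ge3$. Choose $R$ by Proposition 4.2. Then choose $D\ge R$ divisible by $|\mathrm{GL}_n(\mathbb Z/q)|$.

Using $\iota_D$, we obtain subgroups $Y_c\le W_c$ and epimorphisms
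$$\pi:Y_{ij}\to B,\qquad\pi:Y_{i\pm}\to Q.$$
Their kernels $N_c$ are finitely generated and dense. Each $Y_c$ is trivial modulo $q$.

### The complex

We build a finite triangle complex with vertex set $I$. Each oriented edge $e$ from $i$ to $j$ has a reverse $\bar e$, a colour $c(e)=ij$, an arrow $(i,x_e,j)\in\mathcal X$, and a *shift* $w_e\in W_i$. Reverse edges carry inverse arrows. Shifts are trivial unless specified.

Start with one *basic edge* for each arrow of $\mathcal X$. Attach one *basic triangle* to each cycle of three basic edges with product $1$.

We next add triangles that express the generators of each $N_c$ in terms of arrows. For each colour $c$, fix a vertex $i$ carrying $c$ and a vertex $o$ not carrying $c$. Consider the chosen generators $s_1\cdots s_m$ of $N_c$ and their prefixes $w_0,\dots,w_m$. Assign to each position $r$ a vertex $j_r\ne o$ not carrying $c$, so that:

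**(5.1)** *Any three consecutive positions receive distinct vertices. Distinct positions whose prefixes lie in the same right $Y_c$-coset receive distinct vertices, even if they belong to different generators.*

This can be done greedily, by (2.2) and the size of $I$.

Define $\nu_r$ on $S_{j_r}$ as follows. If $r>0$, it equals $s_r$ on the colours $j_{r-1}j_r$ and $j_ro$. If $r<m$, it equals $s_{r+1}$ on the colour $j_rj_{r+1}$. Put $x_r=x(j_r,\nu_r)$. We claim that
$$(i,x_r,j_r)\qquad\text{and}\qquad d_r=(j_{r-1},\ x_{r-1}^{-1}s_rx_r,\ j_r)$$
are admissible arrows, and hence lie in $\mathcal X$.

The first fixes the shared colour because $\nu_r$ is undefined there. The second does so because $\nu_{r-1}=\nu_r=s_r$ there. In both cases the frame condition follows by pairing with the $\mathbf e_{tt}^*$ and $\mathbf e_t$, after translating by $x_{r-1}$ in the second case.

The only nonstandard entries of the first arrow come from the zero pairs $\{t,\nu_r(t)\}$. So (A1) and (A2) hold, and any further vertex not carrying $c$ is clean.

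For $d_r$, a letter $s$ on the left side and a letter $t$ on the right side have
$$m_{st}=-3-f_s^{\nu_{r-1}}(v_{s_r})\,f_{s_r}(v_t^{\nu_r})\in\{-3,-12\},$$
and similarly for $m_{ts}$. The vertex $o$ is clean because $\nu_r=s_r$ on the colour $j_ro$. This proves the claim.

Let $e_0$ and $e_m$ be the basic edges with arrows $(i,x_0,j_0)$ and $(i,x_m,j_m)$. For $0<r<m$, add a new edge $e_r$ with arrow $(i,x_r,j_r)$ and shift $w_r$. For $1\le r\le m$, add a triangle $\tau_r$ with sides $e_{r-1},d_r,e_r$. Do this for every colour and every chosen generator.

**Lemma 5.1.** *Two distinct unoriented edges lie in at most one common triangle.*

*Proof.* A new edge lies in exactly two triangles, and these have different vertex sets. Two basic edges lie in at most one basic triangle. It remains to consider the pairs $e_0,d_1$ and $e_m,d_m$.

Their composites are $(i,s_1x_1,j_1)$ and $(i,s_mx_{m-1},j_{m-1})$. These violate (A1). For example, $f_{s_1}(s_1x_1v_t)=3$ for a partner letter $t$ at $j_1$. So these pairs lie in no basic triangle.

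In each pair, exactly one edge has zero pairs. The letter common to these zero pairs determines $c$, and hence $i$. By (5.1), the other endpoint of that edge determines the generator and the position. ∎

A *corner* is an ordered pair $(e,e')$ of distinct edges that leave the same vertex and lie in a common triangle. Put $\delta(e,e')=1$, except that
$$\delta(e_{m-1},e_m)=w_m,\qquad\delta(e_m,e_{m-1})=w_m^{-1}.$$
For every corner, $w_e^{-1}\delta(e,e')w_{e'}$ has length at most one.

Put $\gamma_e=w_ex_ew_{\bar e}^{-1}$. For $y\in Y_{c(e)}$, write $y^e=w_eyw_e^{-1}$, and let $Y_e$ be the group of these elements. The following relations hold in $\Gamma$:
$$\gamma_{\bar e}=\gamma_e^{-1},\qquad\gamma_ey^{\bar e}\gamma_e^{-1}=y^e,\tag{5.2}$$
$$\gamma_e\,\delta(\bar e,e')\,\gamma_{e'}\,\delta(\bar e',e'')\,\gamma_{e''}\,\delta(\bar e'',e)=1.\tag{5.3}$$
In (5.3), the edges $e,e',e''$ traverse a triangle.

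### Vertex groups

Call the groups $Y_c\le L_i$ *plain factors*. Call the groups $Y_e$ with $w_e\in L_i\setminus\{1\}$ and $e$ leaving $i$ *shifted factors*. Let $A_i^+$ be generated by all these factors, and put $A_i=A_i^+\times Y_{i-}$. For every edge $e$ leaving $i$, the group $Y_e$ is a plain or shifted factor.

For edges $e,e'$ leaving $i$, call $g\in A_i$ *short for $(e,e')$* if $W_{c(e)}\,w_e^{-1}gw_{e'}\,W_{c(e')}$ contains an element of length less than $R$.

**Lemma 5.2.**

(a) *$A_i^+$ is the free product of its plain and shifted factors.*

(b) *The short elements for $(e,e')$ form finitely many $(Y_e,Y_{e'})$-double cosets.*

(c) *If $e=e'$, they lie in $Y_e$. If $(e,e')$ is a corner, they lie in $Y_e\delta(e,e')Y_{e'}$.*

*Proof.* Take a reduced word in the factors. Expand each shifted syllable as $wyw^{-1}$, and call $y$ its *core*. A core is flanked by pieces of another colour. Multiplying out adjacent pieces of one colour $c$ therefore gives products $w^{-1}yw'$, where $y$ is a plain syllable and some terms may be absent.

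By (2.2), such a product can be trivial only if both $w$ and $w'$ are present and $Y_cw=Y_cw'$. If they come from the same factor, then $y$ is present and the product is nontrivial. If they come from different factors, then the two neighbouring cores have different colours by (5.1). So every core survives as a syllable of the normal form in $L_i$. This proves (a).

Now let $(g,h)\in A_i^+\times Y_{i-}$ be short. We may assume that $g$ neither begins with a syllable in $Y_e$ nor ends with one in $Y_{e'}$. Let $\kappa$ be the $L_i$-component of $w_e^{-1}gw_{e'}$. The shortest element of its double coset is obtained by deleting a first syllable of colour $c(e)$ and a last syllable of colour $c(e')$.

The same expansion shows that every core of $g$ survives these deletions. By (2.1), $g$ has no shifted syllables. Likewise every plain syllable survives, unless it merges with $w_e^{-1}$ or $w_{e'}$. So $g$ has at most two syllables, and the merged products have length less than $R$. There are finitely many possibilities for them. The $W_{i-}$-component is also short, which leaves finitely many possibilities for $h$. This proves (b).

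In the situation of (c), both shifts lie in a single $W_c$ with $c\ne c(e),c(e')$. The preceding argument shows that $(g,h)$ is an element $y\in Y_c$ with $|w_e^{-1}yw_{e'}|<R$. By (2.1) there is at most one such $y$. It must be $1$ if $e=e'$, and $\delta(e,e')$ for a corner. ∎

**Proposition 5.3.** *Let $G$ be finite. Suppose that homomorphisms $\chi_i:A_i\to G$ and elements $\chi_e\in G$, in place of the $\gamma_e$, satisfy (5.2) and (5.3). Then there are $g_i\in G$ and a homomorphism $\theta:\Gamma\to G$ such that*
$$\chi_i(a)=g_i\theta(a)g_i^{-1},\qquad\chi_e=g_i\theta(\gamma_e)g_j^{-1}$$
*for all $a\in A_i$ and all edges $e$ from $i$ to $j$.*

*Proof.* The basic triangles of identity arrows show that the values on the edges $(i,1,j)$ have the form $g_ig_j^{-1}$. So we may normalize them to $1$. Proposition 3.3 then gives $\theta$ with $\chi_e=\theta(\gamma_e)$ on all basic edges.

For a chosen generator of $N_c$, the triangles $\tau_1,\dots,\tau_{m-1}$ successively give $\chi_{e_r}=\theta(\gamma_{e_r})$. The last triangle gives $\chi_i(w_m)=\theta(w_m)$. Thus $\chi_i=\theta$ on $N_c$, and by density on $Y_c$.

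Finally, (5.2) transfers this equality to the other vertex carrying $c$, if there is one, and then to all shifted factors. ∎

## 6. The subgroup

### The fibre products

Let $\bar A_i$ be the free product of $Q$ and one copy $B_\alpha$ of $B$ for each factor $\alpha\ne Y_{i+}$ of $A_i^+$. By Lemma 5.2(a), the maps $\pi$ define an epimorphism $A_i^+\to\bar A_i$, written $g\mapsto\bar g$. Let $\alpha(e)$ denote the factor $Y_e$.

Let $\Phi_i\subset A_i$ be a finite set representing all the double cosets in Lemma 5.2(b), for all pairs of edges leaving $i$. Choose a finite-index subgroup of $F$ that avoids every $B$-syllable of every $\bar g$ with $(g,h)\in\bigcup_i\Phi_i$. In this subgroup choose freely independent elements $u_\tau$, one for each triangle.

Let $E_i$ be free on symbols $z_e$, for edges leaving $i$, and $z_\tau$, for triangles at $i$. Let $U_i$ be the quotient of $E_i*\mathop{\ast}_\alpha B_\alpha$ by the relations
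$$z_e^{-1}z_\tau=u_\tau\in B_{\alpha(e)}\qquad(e\text{ a side of }\tau).$$
The two sides of $\tau$ at $i$ have different colours. So, for fixed $\alpha$, each $\tau$ occurs at most once, and the left-hand sides are freely independent. Thus $U_i$ is a star group.

Consider the elements
$$\pi(h)^{-1}z_e\,b\,\bar g\,b'^{-1}z_{e'}^{-1}\in U_i*Q,\qquad(g,h)\in\Phi_i,\quad b\in B_{\alpha(e)},\quad b'\in B_{\alpha(e')}.\tag{6.1}$$
Their $Q$-syllables lie in a finite set. Lemma 2.1 gives a retraction $U_i*Q\to Q$ that is injective on $U_i$ and kills no nontrivial element (6.1). Identify $U_i$ with its image, and define
$$\varphi_i:A_i^+\to\bar A_i\to U_i*Q\to Q,\qquad P_i=\{(g,h)\in A_i:\varphi_i(g)=\pi(h)\}.$$
The map $\varphi_i$ is onto because of the factor $Y_{i+}$. By (F4), **$P_i$ is finitely presented and $\widehat{P_i}=\widehat{A_i}$.**

**Lemma 6.1.** *For $e\ne e'$, the intersection $z_eB_{\alpha(e)}\cap z_{e'}B_{\alpha(e')}$ is $\{z_\tau\}$ if $(e,e')$ is a corner of $\tau$, and is empty otherwise. If an element (6.1) is trivial in $Q$, then $e=e'$ or $(e,e')$ is a corner.*

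*Proof.* Write $\alpha=\alpha(e)$ and $\alpha'=\alpha(e')$, and suppose $z_eb=z_{e'}b'$. The retraction of $E_i$ that kills the edge symbols is injective on each amalgamated subgroup $K_\alpha$. So $z_e^{-1}z_{e'}\notin K_\alpha$, which forces $\alpha\ne\alpha'$.

The normal form for amalgams now gives $b\in K_\alpha$ and $b'\in K_{\alpha'}$. The retraction shows that both are the same reduced word $\omega$ in the $u_\tau$.

Expand $z_eb$ and $z_{e'}b'$ in $E_i$. They involve disjoint sets of edge symbols, so all edge symbols must cancel in each. No $z_\tau$ can cancel, because $\omega$ is reduced. It follows that:

- $\omega$ begins with a positive letter $u_\tau$, where $\tau$ contains $e$ and $e'$;
- its signs alternate, and its last letter is positive;
- in any subword $u_{\tau'}^{-1}u_{\tau''}$, the two triangles share both their $\alpha$-edge and their $\alpha'$-edge.

Lemma 5.1 excludes such subwords. Hence $\omega=u_\tau$, proving the first claim.

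An element (6.1) that is trivial in $Q$ is trivial in $U_i*Q$. Map $U_i$ to an infinite cyclic group $\langle\zeta\rangle$ by sending every $z_e$ and $z_\tau$ to $\zeta$ and killing the $B_\alpha$. The resulting equation in $\langle\zeta\rangle*Q$ gives $\pi(h)=1$. Thus $b\bar gb'^{-1}\in E_i$.

No syllable of $\bar g$ lies in an amalgamated subgroup. So the normal form forces $\bar g\in B_\alpha B_{\alpha'}$. The two cosets therefore meet, and the first claim applies. ∎

### Generators and relations

Choose $\tilde z_e\in A_i^+$ with $\varphi_i(\tilde z_e)=z_e$. For each $\tau$, choose a lift of $u_\tau$ in each $Y_{ij}$. We write $\tilde u_\tau^e\in Y_e$ for the lift in $Y_{c(e)}$ conjugated by $w_e$. Define
$$t_e=\tilde z_e\gamma_e\tilde z_{\bar e}^{-1},\qquad[y]_e=\tilde z_ey^e\tilde z_e^{-1}\quad(y\in N_{c(e)}),$$
$$p(e,e')=\tilde z_e\tilde u_\tau^e\ \delta(e,e')\ (\tilde z_{e'}\tilde u_\tau^{e'})^{-1}\quad\text{for a corner }(e,e')\text{ of }\tau.$$
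Both $[y]_e$ and $p(e,e')$ lie in $P_i$. For the latter, use $\varphi_i(\tilde z_e\tilde u^e_\tau)=z_\tau$ and the fact that $\delta(e,e')$ lies in some $N_c$.

Relations (5.2) and (5.3) give
$$t_{\bar e}=t_e^{-1},\qquad t_e[y]_{\bar e}t_e^{-1}=[y]_e,\tag{6.2}$$
$$t_e\,p(\bar e,e')\,t_{e'}\,p(\bar e',e'')\,t_{e''}\,p(\bar e'',e)=1.\tag{6.3}$$
Indeed, modulo (5.2), the left side of (6.3) is the conjugate of that of (5.3) by $\tilde z_e\tilde u_\tau^e$.

Let $\mathcal L$ be the groupoid with object set $I$, generated by the groups $P_i$ and symbols $t_e$, subject to (6.2) and (6.3). Let $\Delta$ be its vertex group at $1$. The $P_i$ are finitely presented and the $N_c$ are finitely generated. So **$\Delta$ is finitely presented**. Evaluating the symbols gives $\rho:\mathcal L\to\Gamma$.

**Proposition 6.2.** *The map $\rho$ is injective on $\Delta$. Every element of $\rho(\Delta)$ is trivial modulo $q$ or has spectral radius at least $\lambda$.*

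*Proof.* Conjugate a nontrivial element of $\Delta$, within $\mathcal L$, to a cyclic word with as few symbols $t_e$ as possible. If there are none, it is a nontrivial element of some $P_i\le\Gamma$, and it is trivial modulo $q$.

Otherwise there are at least two. Consider a cyclic subword $t_{\bar e}\,p\,t_{e'}$ with $p\in P_i$. We claim that $a=\tilde z_e^{-1}p\tilde z_{e'}$ is not short for $(e,e')$.

Suppose it is short. Then $a\in Y_e\Phi_iY_{e'}$, and the condition $p\in P_i$ says that an element (6.1) is trivial in $Q$. By Lemma 6.1 there are two cases.

*Case 1: $e=e'$.* By Lemma 5.2(c), $a=y^e$ with $y\in Y_{c(e)}$. Since $p\in P_i$, we have $y\in N_{c(e)}$. So $p=[y]_e$, and (6.2) removes two edge symbols.

*Case 2: $(e,e')$ is a corner of $\tau$.* By Lemma 5.2(c), $a=y^e\delta(e,e')(y'^{\,e'})^{-1}$. The condition $p\in P_i$ gives $z_e\pi(y)=z_{e'}\pi(y')$. By Lemma 6.1, $\pi(y)=\pi(y')=u_\tau$. Hence
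$$p=[y_1]_e\ p(e,e')\ [y_2]_{e'}$$
for some $y_1\in N_{c(e)}$ and $y_2\in N_{c(e')}$. Move the outer factors across the adjacent edge symbols using (6.2). Then (6.3) replaces two edge symbols by one.

Both cases contradict minimality, which proves the claim.

The image of our word is conjugate to a product of matrices $x_e$ alternating with the elements $\kappa=w_e^{-1}aw_{e'}$. By the claim and Proposition 4.2, its spectral radius is at least $\lambda>1$. ∎

**Proposition 6.3.** *The map $\rho$ induces an isomorphism $\widehat\Delta\to\widehat\Gamma$.*

*Proof.* For surjectivity, let $\theta$ map $\Gamma$ to a finite group. Since $\theta(P_i)=\theta(A_i)$, we have $\theta(\gamma_e)\in\theta(P_i)\theta(t_e)\theta(P_j)$. Each generator $x_e$ of $\Gamma$ is a product of $\gamma$'s along a closed path at $1$, using identity arrows. Hence $\theta\rho(\Delta)=\theta(\Gamma)$.

For injectivity, let $\chi$ map $\Delta$ to a finite group $G$, and extend it to $\mathcal L$ using a spanning tree. Since $\widehat{P_i}=\widehat{A_i}$, its restriction to $P_i$ extends to $\chi_i:A_i\to G$. For $e$ from $i$ to $j$, put
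$$\chi_e=\chi_i(\tilde z_e)^{-1}\chi(t_e)\chi_j(\tilde z_{\bar e}).$$
By (6.2), these data satisfy (5.2) for $y\in N_{c(e)}$. By density they satisfy it for all $y\in Y_{c(e)}$. Then (6.3) implies (5.3).

Proposition 5.3 gives $\theta:\Gamma\to G$ with $\chi=g_1(\theta\rho)g_1^{-1}$ on $\Delta$. So every homomorphism from $\Delta$ to a finite group extends to $\Gamma$. ∎

## 7. Proofs of the theorems

*Proof of Theorem A.* Put $\Lambda=\rho(\Delta)\cap\mathrm{SL}_n(\mathbb Z)$. By Propositions 6.2 and 6.3, $\Lambda$ is finitely presented and $\widehat\Lambda\to\widehat{\mathrm{SL}_n(\mathbb Z)}$ is an isomorphism.

The principal congruence subgroup of level $q\ge3$ is torsion-free, so $\Lambda$ is torsion-free by Proposition 6.2. It is therefore a proper subgroup. Being dense, it has infinite index.

Suppose $\Lambda_1,\dots,\Lambda_r$ are such subgroups. By density, each $\Lambda_p$ contains an element $g_p$ with $\operatorname{tr}g_p\ne n$. Construct $\Lambda$ with $q>|\operatorname{tr}g_p-n|$ and with $\lambda$ larger than the spectral radius of $g_p$, for all $p$.

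By Grothendieck's theorem over $\mathbb Z$, an isomorphism $\Lambda_p\to\Lambda$ would extend to an automorphism of $\mathrm{SL}_n(\mathbb Z)$. Every such automorphism is a conjugation in $\mathrm{GL}_n(\mathbb Z)$, possibly composed with inverse transpose [HR]. So $\Lambda$ would contain an element with the characteristic polynomial of $g_p$. This contradicts Proposition 6.2. Hence there are infinitely many isomorphism types. ∎

*Proof of Theorem B.* Embed $\mathcal O$ in $\mathbb R$ and let $\Gamma=\{g\in\mathrm{GL}_n(\mathcal O):\det g=\pm1\}$. Use frames over $\mathcal O$, still requiring their matrices to have entries in $\mathbb Z$. The ring enters in three places.

- *Lemma 3.1.* The kernel of $M'$ is a direct summand of rank greater than $r$. Over a Dedekind domain it contains a free summand of rank $r$, whose complement in $\mathcal O^{n-r}$ is free. So the same column operations apply. The determinant can be corrected on an unused coordinate.
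- *Lemma 3.2.* For $k\ge3$, $\mathrm{SL}_k(\mathcal O)$ is generated by elementary matrices [BMS], and finitely many suffice. The map $K_2(4,\mathcal O)\to K_2(n,\mathcal O)$ is onto [vdK]. So $\Gamma$ again has defining relations that each involve at most four coordinates.
- *Proposition 3.3.* The group $\Gamma$ is finitely presented [BS].

Sections 4–6 then apply unchanged. They give a finitely presented, torsion-free subgroup of $\Gamma$ with the same profinite completion. Its intersection with $\mathrm{SL}_n(\mathcal O)$ is proper and dense, and has the required properties. ∎
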